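# Termination of linear-constraint loops over the rationals and the reals is coNP-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that termination of linear-constraint loops over the rationals is decidable. Over both the rationals and the reals the problem is coNP-complete, and it is in P in every fixed dimension. We also prove that the existence of a multiphase ranking function, with no bound on its depth, is decidable and coNP-complete. The same holds for the existence of a uniform bound on the number of iterations. The proofs reduce these questions to singly non-linear systems of inequalities, in which the non-linear variable is a growth rate.

## 1. Introduction

A *linear-constraint loop* is a system
$$Ax+Bx'\ \rhd\ c,\qquad A,B\in\mathbb Z^{m\times d},\quad c\in\mathbb Z^m,$$
written in binary, where each row uses either $\ge$ or $>$. The loop is *closed* if no row is strict. A *run* over $\mathbb D\in\{\mathbb Z,\mathbb Q,\mathbb R\}$ is an infinite sequence $x(0),x(1),\dots$ in $\mathbb D^d$ whose consecutive pairs satisfy the system. The loop *terminates over* $\mathbb D$ if it has no such run. It is *bounded* if, for some $k$, no sequence of $k$ consecutive transitions exists.

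A *multiphase ranking function* (MΦRF) of depth $k$ is a tuple of affine functions $f_1,\dots,f_k$ with the following property. For every transition $(x,x')$ there is an $i$ such that $f_i(x)\ge0$, $f_j(x)\le 0$ for $j<i$, and $f_j(x)-f_j(x')\ge1$ for $j\le i$.

### Previous results

For deterministic affine updates, termination is decidable over $\mathbb R$ (Tiwari [19]), $\mathbb Q$ (Braverman [6]) and $\mathbb Z$ (Hosseini, Ouaknine and Worrell [11]). For general loops, the survey [5] lists decidability over each of the three domains as a major open problem.

Over $\mathbb R$, Guilmant, Lefaucheux, Ouaknine and Worrell [10] decided the case $d=2$, and Goliasova and Karimov [9] placed it in P. The strongest result to date is due to Karimov, Ouaknine and Worrell [12]: termination of closed loops over $\mathbb R$ is decidable in every dimension. They show that a non-terminating loop has an exponential-polynomial run, and they reduce non-termination to the existential theory of the reals. This gives polynomial time in fixed dimension. They note that their result does not apply over $\mathbb Q$ or $\mathbb Z$.

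Ben-Amram and Genaim [4] decide in polynomial time whether a closed loop has an MΦRF of a given depth. They ask whether existence is decidable without a depth bound. This question was studied further, and left open, in [3]. Frohn, Giesl, Giesl and Lommen [8] decide boundedness for deterministic affine loops with real eigenvalues.

### New results

**Theorem 1.** Termination of linear-constraint loops over $\mathbb Q$ is decidable. Over each of $\mathbb Q$ and $\mathbb R$ it is coNP-complete, and it is in P for every fixed $d$. The upper bounds allow strict rows. The lower bound holds for closed loops.

**Theorem 2.** For closed loops over $\mathbb Q$ or $\mathbb R$, each of the following problems is coNP-complete:

1. Does the loop have an MΦRF of some depth?
2. Is the loop bounded?

The fixed-dimension bound for closed loops over $\mathbb R$ is already in [12]. We do not settle termination over $\mathbb Z$.

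The rational and real problems differ. Consider the loop
$$x\ge2,\qquad x'=y,\qquad y'=3x-y.$$
It has the real run $x(n)=2\alpha^n$, where $\alpha=(\sqrt{13}-1)/2$. The conjugate of $\alpha$ is negative and has larger modulus. It occurs in every nonzero rational solution of the recurrence, so the loop terminates over $\mathbb Q$. If the last equation is relaxed to $|y'-3x+y|\le1$, the same rate becomes usable: rounding $3\alpha^n$ to nearby rationals gives a run. Theorem 4 describes exactly when a rate can be used over $\mathbb Q$.

### Method and credit

Baumann, Keskin, Meyer and Zetzsche [1] introduced *singly non-linear systems* $M(\lambda)u\ge b(\lambda)$ to study separability of Büchi VASS. Their idea is to eliminate the linear unknowns $u$ by Cramer's rule and then control $\lambda$ by root separation. It applies to loops because $x(n)=\lambda^nu$, with $\lambda>0$, satisfies $Ax+Bx'\ge0$ exactly when $(A+\lambda B)u\ge0$. We show that non-termination is witnessed by a short list of solutions of singly non-linear systems. These solutions interact only through their sign patterns and the order of their rates.

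Our induction removes the fastest rate and uses summability of what remains. The proof in [12] has this shape too, although we use none of its results. Galois conjugation was used for deterministic rational loops by Braverman [6]. The local-to-global step in Section 5 is in the spirit of Einsiedler, Mouat and Tuncel [7]. Section 6 adapts Matsui's idea [15] of forcing Boolean values with a single square.

## 2. Tools

We write $M_I$ for the rows of $M$ indexed by $I$, and $M_{R,C}$ for a submatrix. Vector inequalities are entrywise.

A function in $\mathbb R(\lambda)$ is *positive at* $r^+$, where $0\le r<\infty$, if it is positive immediately to the right of $r$. Positivity at $r^-$, where $0<r\le\infty$, is defined likewise. Each choice makes $\mathbb R(\lambda)$ an ordered field.

Farkas' lemma and the finite generation of polyhedral cones hold over every ordered field, with the usual proofs [18]. So do the following two facts.

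**(B) Basic solutions.** If $Mu\ge b$ is solvable, it has a solution with $u_C=M_{R,C}^{-1}b_R$ and all other coordinates zero, for some nonsingular, possibly empty, submatrix $M_{R,C}$.

**(S) Stiemke's alternative.** For a set $Z$ of rows, exactly one of the following holds:

- some $u$ satisfies $M_Zu=0$, $Mu\ge0$ and $Mu\ne0$;
- some row vector $y$ satisfies $yM=0$ and $y_i>0$ for all $i\notin Z$.

A real algebraic number $\alpha$ is encoded by its minimal polynomial and an isolating interval. Elements of $\mathbb Q(\alpha)$ are encoded as quotients of integer polynomials in $\alpha$. In polynomial time one can validate such encodings, determine signs in $\mathbb Q(\alpha)$, and compare two algebraic numbers [2, 14].

Call $\alpha>0$ *dominant* if it is algebraic and none of its Galois conjugates has modulus greater than $\alpha$. Positive rationals are dominant. Dominance can be tested in polynomial time, because its failure is an existential sentence in three real variables [2].

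The next lemma is the argument of [1], adapted to real solutions and to ordered lists of solutions.

**Lemma 3.** Let $M(\lambda)u\ge b(\lambda)$ have densely encoded entries in $\mathbb Z[\lambda]$ and $\nu$ linear unknowns, and let $k$ be given in unary. There is a finite set $\mathcal C$ of pairs $(\alpha,u)$, with $\alpha>0$ algebraic and $u\in\mathbb Q(\alpha)^\nu$, each of polynomial encoding size, with the following property.

Suppose that at most $k$ subsystems (subsets of the rows) have respective real solutions $(\alpha_j,u_j)$ with $\alpha_1>\alpha_2>\dots>0$. Then they have solutions $(\alpha'_j,u'_j)\in\mathcal C$ with $\alpha_1'>\alpha_2'>\dots>0$, where each $\alpha'_j$ is rational or equals $\alpha_j$.

For fixed $\nu$, the set $\mathcal C$ is computable in polynomial time.

*Proof.* At the basic point given by $R$ and $C$,
$$M_iu-b_i=-\det\begin{pmatrix}M_{R,C}&b_R\\ M_{i,C}&b_i\end{pmatrix}\Big/\det M_{R,C}.$$
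By (B), solvability of a subsystem at $\lambda=\alpha$ therefore depends only on the signs at $\alpha$ of the minors of $(M\mid b)$. Let $\Lambda$ be the set of positive roots of the nonzero minors. Solvability is constant on each component of $(0,\infty)\setminus\Lambda$.

The minors, and hence their irreducible factors, have polynomial degree and coefficient length. Apply Cauchy's root bound and Rump's separation bound [17] to $\lambda$ times a product of two minors. This gives an integer $H$ of polynomial length such that $\Lambda\subset(0,H)$ and distinct points of $\Lambda\cup\{0\}$ are more than $1/H$ apart. So we can select $k$ rationals of polynomial size in each component.

Let $\mathcal C$ consist of the pairs $(\alpha,u)$ where $\alpha$ is a selected rational or lies in $\Lambda$, and $u$ is a basic point at $\alpha$. Cramer's rule bounds their size. Keep each $\alpha_j\in\Lambda$, and move the other $\alpha_j$ to selected rationals in the same components, preserving their order. Then apply (B).

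For fixed $\nu$ there are only polynomially many minors and pairs $(R,C)$. ∎

## 3. Certificates of non-termination

Add a variable $h$ with the constraints $h'=h$ and $h>0$, and replace $c$ by $ch$. Dividing a run by $h$ shows that this preserves termination over both $\mathbb Q$ and $\mathbb R$. In Sections 3 and 4 we therefore assume $c=0$, and $d$ denotes the new dimension.

Put
$$P(\lambda)=A+\lambda B,$$
and let $\sigma$ be the shift, $(\sigma x)(n)=x(n+1)$. The *slack* of a sequence $x$ is $P(\sigma)x$.

For a vector $w$ of real rational functions and $\alpha>0$, define the sequence
$$[w]_\alpha(n)=\operatorname{Res}_{\lambda=\alpha}\lambda^nw(\lambda).$$
Since $\sigma[w]_\alpha=[\lambda w]_\alpha$, the slack of $[w]_\alpha$ is $[Pw]_\alpha$.

If a scalar function $v$ has no pole at $\alpha$, then $[v]_\alpha=0$. If its Laurent expansion begins with $\gamma(\lambda-\alpha)^{-e}$, where $e\ge1$, then $[v]_\alpha(n)=\alpha^np(n)$. Here $p$ is a polynomial of degree $e-1$ whose leading coefficient has the sign of $\gamma$. We call the pole *positive* if $\gamma>0$.

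Let $N=2d+1$. A *mode* is a pair $(\alpha,w)$ with *rate* $\alpha>0$ and
$$w=\sum_{l=-N}^{N}w_l(\lambda-\alpha)^l,\qquad w_l\in\mathbb R^d.$$
It *touches* row $i$ if $P_iw$ has a pole at $\alpha$.

A *certificate* is a list of at most $2d$ modes $(\alpha_j,w^j)$, with $\alpha_1>\alpha_2>\cdots$, such that:

- **(C1)** Every strict row is touched by some mode.
- **(C2)** If mode $j$ is the first to touch row $i$, then the pole of $P_iw^j$ at $\alpha_j$ is positive.

Let $Z$ be the set of rows touched by no mode. The list is a *$\mathbb Q$-certificate* if also:

- **(C3)** For each $j$, either $\alpha_j$ is dominant or $P_Zw^j=0$ identically.

**Theorem 4.** The loop has a real run if and only if it has a certificate. It has a rational run if and only if it has a $\mathbb Q$-certificate.

We first show that certificates can be made small and that they yield runs. Section 4 proves the converse.

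**Lemma 5.** If a certificate, or a $\mathbb Q$-certificate, exists, then one of the same kind exists that has polynomial size, algebraic rates, and $w^j_l\in\mathbb Q(\alpha_j)^d$. For fixed $d$, its modes can be taken from a set computable in polynomial time.

*Proof.* The coefficient of $(\lambda-\alpha)^l$ in $P_iw$ is
$$\varphi_{i,l}=(A_i+\alpha B_i)w_l+B_iw_{l-1}\qquad(-N\le l\le N+1),$$
where $w_{-N-1}=w_{N+1}=0$. The inequalities $\pm\varphi_{i,l}\ge0$ and $\pm\varphi_{i,l}\ge1$ form a singly non-linear system in $\alpha$ and $d(2N+1)$ linear unknowns.

After positive scaling, each mode satisfies a subsystem that fixes the signs of all its $\varphi_{i,l}$. Apply Lemma 3 to these subsystems, with $k=2d$. Conditions (C1) and (C2), the set $Z$, and the identities $P_Zw^j=0$ depend only on these signs. A dominant rate is either unchanged or replaced by a rational one. ∎

**From a certificate to a real run.** Let $x^j=[w^j]_{\alpha_j}$ and $x=\sum_jx^j$. Rows in $Z$ have zero slack. If mode $j$ is the first to touch row $i$, the slack of that row is $(\gamma+o(1))n^e\alpha_j^n$ for some $\gamma>0$ and $e\ge0$. Hence a tail of $x$ is a run.

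**From a $\mathbb Q$-certificate to a rational run.** Take the certificate from Lemma 5. We replace each $x^j$ by a rational sequence $\tilde x^j$. Write $(\alpha,w)$ for mode $j$. The slack of $x^j$ in row $i$ is $\alpha^np_i(n)$, where $p_i$ has coefficients in $\mathbb Q(\alpha)$.

*Suppose $\alpha$ is dominant.* Let $f$ be its minimal polynomial. The real polynomial $f(\lambda)/((\lambda-\alpha)f'(\alpha))$ equals $1$ at $\alpha$ and $0$ at the other conjugates. Approximate it by a rational polynomial and evaluate at $\alpha$. This gives $\theta\in\mathbb Q(\alpha)$ arbitrarily close to $1$, whose images under all other embeddings $\iota:\mathbb Q(\alpha)\to\mathbb C$ are arbitrarily small.

Put $\tilde x^j(n)=\operatorname{Tr}_{\mathbb Q(\alpha)/\mathbb Q}(\theta x^j(n))$. Its slack in row $i$ is
$$\sum_\iota \iota(\theta)\,\iota(\alpha)^n\,(\iota p_i)(n).$$
This vanishes if $p_i=0$. Otherwise it is $O(n^{\deg p_i}\alpha^n)$, since $|\iota(\alpha)|\le\alpha$ and $\deg\iota p_i=\deg p_i$. For a close enough approximation, it is eventually at least $\frac12\alpha^np_i(n)$ in every row where $p_i$ has positive leading coefficient.

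*Suppose $P_Zw=0$.* Let $G$ be a matrix over $\mathbb Q[\lambda]$ whose columns form a basis of $\ker P_Z$ over $\mathbb Q(\lambda)$, and hence over $\mathbb R(\lambda)$. Then $w=Gg$ for some vector $g$ over $\mathbb R(\lambda)$, so $x^j=G(\sigma)[g]_\alpha$.

Choose a rational sequence $q$ with $\|q(n)-[g]_\alpha(n)\|\le1/n!$, and put $\tilde x^j=G(\sigma)q$. Its slack on $Z$ is exactly zero. Its other slacks differ from those of $x^j$ by $O(1/n!)$.

Now consider $\sum_j\tilde x^j$. Its slack on $Z$ is zero. Let mode $j$ be the first to touch row $i$. In that row, earlier modes contribute $O(1/n!)$ and later modes contribute $o(\alpha_j^n)$. Mode $j$ eventually contributes at least a positive constant times $\alpha_j^n$. So a tail is a rational run. ∎

**The upper bounds in Theorem 1.** Given Theorem 4, non-termination is in NP: guess the certificate of Lemma 5 and verify it. The verifier determines signs in each field $\mathbb Q(\alpha_j)$ separately, compares the rates, and tests dominance. It never works in the field generated by all the rates together. For fixed $d$, try all lists of at most $2d$ modes from the set in Lemma 5.

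## 4. Every run yields a certificate

Fix a run $x$ with slack $s\ge0$. After passing to a tail, each $s_i$ is either identically zero or nonzero infinitely often. Let $Z$ be the set of rows of the first kind. It contains no strict row. We construct a certificate whose untouched rows are exactly $Z$.

Put $b=Bx(0)$ and $\hat s=\sum_ns(n)\lambda^{-n-1}$, and define $\hat x$ likewise. As formal series, $\hat s=P\hat x-b$. So for every set $I$ of rows and every $y\in\mathbb R(\lambda)^I$,
$$yP_I=0\quad\Longrightarrow\quad y\hat s_I=-yb_I.\tag{1}$$

The *growth rate* of $I$ is
$$r(I)=\limsup_n\Big(\sum_{i\in I}s_i(n)\Big)^{1/n}\in[0,\infty].$$
On the region $|\lambda|>r(I)$, the conclusion of (1) is an identity of meromorphic functions.

We say that $I$ *converges at* $\mu\in(0,\infty)$ if $\sum_ns_i(n)\mu^{-n}<\infty$ for all $i\in I$. By convention, every set converges at $\infty$. Convergence at $\mu$ implies $r(I)\le\mu$.

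The next two lemmas each supply one mode. Together they cover all cases.

**Lemma 6.** Let $Z\subsetneq I$ and $r=r(I)$. Suppose that $r=0$ or that $I$ converges at $r$. Order $\mathbb R(\lambda)$ at $0^+$ if $r=0$, and at $r^-$ otherwise. Then some $u\in\mathbb R(\lambda)^d$ satisfies $P_Zu=0$, $P_Iu\ge0$ and $P_Iu\ne0$.

*Proof.* Suppose not. By (S), there is $y$ with $yP_I=0$ and $y_i>0$ on $J=I\setminus Z$. Multiplying by the square of a common denominator makes $y$ polynomial. Then
$$\sum_{i\in J}y_i(\sigma)s_i=0.\tag{2}$$
Below, $\kappa>1$ is a sufficiently large constant. For a summable sequence $a$, write $(Ta)(n)=\sum_{l\ge n}a(l)$.

*Case $r=\infty$.* Each $y_i$ has positive leading coefficient. Let $e_i=\deg y_i$ and $t(n)=\sum_{i\in J}\sum_{l<n+e_i}s_i(l)$. By (2),
$$t(n+1)-t(n)=\sum_{i\in J}s_i(n+e_i)\le\kappa\, t(n).$$
So $t$ grows at most exponentially, which contradicts $r=\infty$.

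*Case $r=0$.* The lowest nonzero coefficient of $y_i$, in degree $e_i$ say, is positive. Let $t(n)=\sum_{i\in J}(Ts_i)(n+e_i)$, which is positive. By (2),
$$t(n)-t(n+1)=\sum_{i\in J}s_i(n+e_i)\le\kappa\,t(n+1).$$
So $t(n)\ge t(0)(1+\kappa)^{-n}$. But $r=0$ makes $t$ decay faster than every exponential.

*Case $0<r<\infty$.* Replacing $s_i(n)$ by $s_i(n)r^{-n}$ and $y_i(\lambda)$ by $y_i(r\lambda)$, we may assume $r=1$. The following claim then gives a contradiction.

> If nonnegative summable sequences $s_i$ satisfy (2), with all $y_i$ positive at $1^-$, then they decay exponentially.

We use induction on the sum of the multiplicities of $1$ as a root of the $y_i$. Write $y_i=y_i(1)+(1-\lambda)q_i$, and let $J_0=\{i:y_i(1)>0\}$. For $i\notin J_0$ we have $y_i(1)=0$.

The operator $T$ commutes with $\sigma$, and $T(1-\sigma)$ is the identity on summable sequences. Applying $T$ to (2) gives
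$$\sum_{i\in J_0}y_i(1)\,Ts_i=-\sum_{i\in J}q_i(\sigma)s_i.\tag{3}$$
The right side is summable, so $Ts_i$ is summable for every $i\in J_0$.

Suppose $J_0=J$. Put $t=\sum_iTs_i$, and take $L\ge1$ larger than every $\deg q_i$. By (3), $t(n)\le\kappa\,(t(n)-t(n+L))$. Hence $t(n+L)\le(1-1/\kappa)t(n)$. Since $s_i\le t$, the claim follows.

Otherwise, write the same summed relation as
$$\sum_{i\in J_0}y_i(\sigma)\,Ts_i+\sum_{i\in J\setminus J_0}q_i(\sigma)s_i=0.$$
Its sequences are nonnegative and summable. Its polynomials are positive at $1^-$, and their total multiplicity at $1$ is smaller. The induction hypothesis and $s_i\le Ts_i$ give the claim. ∎

**Lemma 7.** Let $Z\subsetneq I$ and $0<r=r(I)<\infty$. Suppose that
$$D=\Big\{i\in I:\sum_ns_i(n)r^{-n}=\infty\Big\}$$
is nonempty. Then some mode $(r,w)$ touches every row of $D$ and no row of $Z$, and has a positive pole in every row of $I$ that it touches. If $x$ is rational and $r$ is not dominant, we can also ensure that $P_Zw=0$.

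*Proof.* **Step 1: creating the poles.** Order $\mathbb R(\lambda)$ at $r^+$. The cone
$$Y=\{y\in\mathbb R(\lambda)^I:\ yP_I=0,\ y_i\ge0\text{ for }i\notin Z\}$$
is finitely generated. Let $y$ be a generator. By (1), $-yb_I\ge0$.

If $j\in D$ and $y_j\neq0$, then (1) also gives $-yb_I/y_j\ge\hat s_j$ at all real $\lambda$ slightly larger than $r$. By monotone convergence, $\hat s_j(\lambda)\to\infty$ as $\lambda\downarrow r$. So the rational function $-yb_I/y_j$ has a positive pole at $r$.

Hence, for a sufficiently small real $\varepsilon>0$,
$$yb_I+\frac{\varepsilon}{\lambda-r}\sum_{j\in D}y_j\le0$$
holds for every generator, and so on all of $Y$. By Farkas' lemma, the system
$$P_Zu=b_Z,\qquad P_iu\ge b_i+\frac{\varepsilon}{\lambda-r}\ \ (i\in D),\qquad P_iu\ge b_i\ \ (i\in I\setminus(Z\cup D))$$
is solvable over $\mathbb R(\lambda)$.

By (B), take a solution $u=U/((\lambda-r)\Delta)$, where $\Delta$ is a minor of $P$ and $U$ is a polynomial vector, both of degree at most $d$. At $r$, the vector $P_Iu$ has a pole in every row of $D$ and in no row of $Z$, and all its poles there are positive.

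**Step 2: the rational correction.** Suppose that $x$ is rational and $r$ is not dominant. We construct $u_0\in\mathbb Q(\lambda)^d$ such that $P_Zu_0=b_Z$ and $P_Iu_0$ has no pole at $r$.

If $r$ is algebraic, let $r'$ be a conjugate with $|r'|>r$. If $r$ is transcendental, let $r'>r$ be transcendental. In either case, a function in $\mathbb Q(\lambda)$ has a pole at $r$ exactly when it has one at $r'$.

Working over $\mathbb Q(\lambda)$, fix a row basis $R_0$ of $P_Z$ and a column basis $C$ of $P_I$. Among the row bases $R\supseteq R_0$ of $P_I$, choose one for which $\Delta_0=\det P_{R,C}$ vanishes to the least order at $r'$. Write
$$P_i=\sum_{j\in R}\gamma_{ij}P_j\qquad(i\in I).$$
By Cramer's rule, $\gamma_{ij}\Delta_0$ is the determinant obtained by replacing row $j$ with row $i$. By the choice of $R$, the function $\gamma_{ij}$ therefore has no pole at $r'$ when $j\in R\setminus R_0$. Also, $\gamma_{ij}=0$ when $i\in Z$ and $j\notin R_0$.

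Let $u_0$ be the solution of $P_Ru_0=b_R$ supported on $C$. Since $b$ is rational, $u_0=U_0/\Delta_0$ with $U_0\in\mathbb Q[\lambda]^d$ of degree at most $d$. Using (1) and $\hat s_Z=0$, we get
$$P_iu_0-b_i=\sum_{j\in R}\gamma_{ij}b_j-b_i=\hat s_i-\sum_{j\in R\setminus R_0}\gamma_{ij}\hat s_j\qquad(i\in I).$$
The right side vanishes for $i\in Z$. It has no pole at $r'$, because $|r'|>r(I)$. The left side lies in $\mathbb Q(\lambda)$, so it has no pole at $r$ either.

Thus $P_Z(u-u_0)=0$, and $P_I(u-u_0)$ has the same principal part at $r$ as $P_Iu$. When this step does not apply, put $u_0=0$ and $\Delta_0=1$.

**Step 3: normal form.** We have $u-u_0=W/((\lambda-r)\Delta\Delta_0)$ with $\deg W\le N$. Write the denominator as $(\lambda-r)^eg$, where $g(r)\ne0$ and $e\le N$. Put
$$w=\frac{g}{g(r)}(u-u_0)=\frac{W}{g(r)(\lambda-r)^e}.$$
Then $(r,w)$ is a mode. The factor $g/g(r)$ equals $1$ at $r$, so it preserves the presence and sign of every pole there. ∎

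**Lemma 8.** Let $I\supseteq Z$ converge at $\mu\in(0,\infty]$. There is a list of at most $\operatorname{rank}(A_I\mid B_I)$ modes, with strictly decreasing rates below $\mu$, such that:

- it touches every row of $I\setminus Z$ and no row of $Z$;
- it satisfies (C2) for the rows of $I$;
- if $x$ is rational, each mode $(\alpha,w)$ has $\alpha$ dominant or $P_Zw=0$.

*Proof.* We use induction on $|I|$. For $I=Z$, take the empty list.

Otherwise let $r=r(I)\le\mu$. We choose a first mode, let $I'$ be the set of rows of $I$ that it does not touch, and append a list for $I'$. In each case below, $Z\subseteq I'\subsetneq I$. The pairs $(a,a')\in\mathbb R^{2d}$ for which $(a+\lambda a')w$ has no pole form a linear subspace. So the rank drops from $I$ to $I'$, which gives the bound on the length.

Suppose $0<r<\infty$ and $I$ does not converge at $r$. Then $r<\mu$. Take the mode from Lemma 7. As $I'\cap D=\emptyset$, the set $I'$ converges at $r$. Apply the induction hypothesis to $(I',r)$.

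In all other cases, take $u$ from Lemma 6 and put $I'=\{i\in I:P_iu=0\}$. Let $\alpha>0$ be rational and sufficiently close to $r$, on the side used in that lemma. The mode $w=u(\alpha)/(\lambda-\alpha)$ satisfies
$$P_iw=\frac{P_i(\alpha)u(\alpha)}{\lambda-\alpha}+B_iu(\alpha).$$
So it has positive poles on $I\setminus I'$ and touches no row of $I'$. Its rate is rational, hence dominant.

If $r>0$, first apply the induction hypothesis to $(I',r)$. Then choose $\alpha<r$ above all the resulting rates. If $r=0$, first choose $\alpha<\mu$. Then $I'$ converges at $\alpha$, and we apply the induction hypothesis to $(I',\alpha)$. ∎

Taking $I$ to be all rows and $\mu=\infty$ completes the proof of Theorem 4, and of the upper bounds in Theorem 1.

## 5. Ranking functions and boundedness

We return to a closed loop $Ax+Bx'\ge c$, without homogenizing, and again put $P(\lambda)=A+\lambda B$. For $\beta\in\{0,1\}$, consider the following condition.

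> **(E$_\beta$)** There is a row vector $y\in\mathbb R[t]^m$ with nonnegative coefficients such that $y(t)P(\beta+t)=0$ and $y(1-\beta)\,c>0$.

For each degree of $y$ this is a rational linear program, so it does not matter whether we work over $\mathbb Q$ or $\mathbb R$.

**Lemma 9.** The loop is bounded if and only if (E$_0$) holds. It has an MΦRF if and only if (E$_1$) holds.

*Proof.* By Farkas' lemma, the system $Ax(n)+Bx(n+1)\ge c$ for $0\le n\le k$ is infeasible exactly when there are multipliers $y^{(0)},\dots,y^{(k)}\ge0$ for which $\sum_ny^{(n)}t^n$ satisfies (E$_0$). This proves the first statement.

If there are no transitions, an MΦRF exists, and Farkas' lemma gives a constant $y$ satisfying (E$_1$). So assume that a transition exists.

Ben-Amram and Genaim [4, Section 3] prove that an MΦRF exists exactly when a *nested* ranking function [13] exists. This is a tuple of affine functions such that, with $f_0=0$, every transition satisfies
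$$f_i(x)-f_i(x')+f_{i-1}(x)\ge1\quad(1\le i\le k),\qquad f_k(x)\ge0.$$

Put $\delta=x'-x$, so that the loop reads $(A+B)x+B\delta\ge c$. Let $\ell_i$ be the linear part of $f_i$, with $\ell_0=\ell_{k+1}=0$. The conditions become
$$\ell_ix-\ell_{i+1}\delta\ge\kappa_i\qquad(0\le i\le k).$$
Here $\kappa_0=1$, while $\kappa_1,\dots,\kappa_k$ can be chosen freely through the constant terms of the $f_i$.

By the affine form of Farkas' lemma, these conditions can be met exactly when there are $y^{(i)}\ge0$ with
$$y^{(i)}(A+B)=\ell_i,\qquad y^{(i)}B=-\ell_{i+1},\qquad y^{(0)}c\ge1.$$
Eliminating the $\ell_i$ gives, up to scaling, (E$_1$) for $y=\sum_iy^{(i)}t^i$. ∎

Fix $\beta$, and put $M(t)=P(\beta+t)$ and $t_0=1-\beta$. For a set $I$ of rows, let
$$L_I=\{y\in\mathbb R[t]^I:yM_I=0\},\qquad V_I=\{y\in L_I:\deg y\le d\}.$$
A basis of $V_I$ with integer coefficients is computable in polynomial time.

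**Lemma 10.** For $y\in L_I$ and $\tau\ge0$, there is $\tilde y\in V_I$ with $\tilde y(\tau)=y(\tau)$. If $y\ge0$ at $\tau^+$, we can also ensure that $\tilde y\ge0$ at $\tau^+$.

*Proof.* Order $\mathbb R(t)$ at $\tau^+$. Intersect the left kernel of $M_I$ with a closed orthant containing $y$. Write $y=\sum_jg_jz^j$, where $g_j\ge0$ and the $z^j$ span extreme rays of this pointed cone.

The rows in the support of $z^j$ have a one-dimensional left kernel. By Cramer's rule, we may take the nonzero entries of $z^j$ to be minors of $M$, up to sign. After dividing by their greatest common divisor, taken positive at $\tau^+$, we have $z^j\in V_I$ and $z^j(\tau)\ne0$.

There is no cancellation in the sum, so $|g_jz^j_i|\le|y_i|$ for all $i$. Hence $g_j$ has no pole at $\tau$. Take $\tilde y=\sum_jg_j(\tau)z^j$, which lies in the same orthant. ∎

Call $i\in I$ *removable from $I$* if, for some $\tau>0$, every $y\in V_I$ with $y(\tau)\ge0$ has $y_i(\tau)=0$. Call $I$ *live* if some $y\in V_I$ is nonnegative at $t_0^+$ and satisfies $y(t_0)c_I>0$.

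**Lemma 11.** Condition (E$_\beta$) fails if and only if successive removals lead from the set of all rows to a set that is not live.

*Proof.* Suppose $y$ satisfies (E$_\beta$). Its nonzero entries are positive on $(0,\infty)$. By Lemma 10, no row in its support is ever removed, and every set reached is live.

Conversely, remove rows until none is removable, and suppose that the resulting set $I$ is live, with witness $y^*$. We prove (E$_\beta$).

*Local positivity.* Fix $\tau>0$. No row is removable, so summing one vector per row gives $y^\tau\in V_I$ with $y^\tau(\tau)>0$ in every entry.

There are also elements of $L_I$ that are strictly positive at $0^+$ and at $\infty^-$, respectively. Otherwise (S) would give $u\in\mathbb R(t)^d$ with $M_Iu\ge0$ and $M_Iu\ne0$ in the order concerned. Evaluating at a nearby $\tau$ would contradict $y^\tau(\tau)M_I(\tau)=0$.

*Global positivity.* By compactness, there are $0<\tau_1<\dots<\tau_k$ and $z^0,\dots,z^k\in L_I$ that are strictly positive on
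$$(0,\tau_1],\quad[\tau_1,\tau_2],\quad\dots,\quad[\tau_k,\infty),$$
respectively. Suppose that $z\in L_I$ is strictly positive on $(0,\tau_j]$. For a large integer $K$, the vector
$$z+(t/\tau_j)^Kz^j$$
is then strictly positive on $(0,\tau_j]$ and on the next interval.

Indeed, both terms are positive in a neighbourhood of $\tau_j$. To the left of that neighbourhood, $|z_i^j|/z_i=O(t^{-e})$ for some $e$, so the first term dominates uniformly for large $K$. On the rest of the next interval, $|z_i|/z_i^j=O(t^e)$ for some $e$, so the second term dominates.

By induction, some $z\in L_I$ is strictly positive on $(0,\infty)$.

*The value at $t_0$.* Put $p=t^e(y^*+\varepsilon z)$. Here $e=0$ if $t_0=0$. If $t_0=1$, then $e$ is the largest order of vanishing of an entry of $z$ at $0$.

For small $\varepsilon>0$ we have $p(t_0)c_I>0$. Also, for some $\delta>0$, the vector $p(t)$ is strictly positive whenever $t>0$ and $|t-t_0|<\delta$. On the rest of $(0,\infty)$, each $|p_i|/z_i$ is bounded by a polynomial. So for large $K$,
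$$y=p+K(t-t_0)^2(1+t)^Kz$$
is strictly positive on $(0,\infty)$. It lies in $L_I$ and satisfies $y(t_0)c_I>0$.

*Nonnegative coefficients.* Pólya's theorem [16] implies that a polynomial positive on $(0,\infty)$ has nonnegative coefficients after multiplication by any sufficiently high power of $1+t$. (Factor out a power of $t$ first.) Multiply $y$ by such a power and extend it by zero outside $I$. This proves (E$_\beta$). ∎

**The upper bounds in Theorem 2.** We show that failure of (E$_\beta$) is in NP. Guess at most $m$ removals.

To certify one removal, let the rows of $Y(t)$ be a basis of $V_I$. By Farkas' lemma, $i$ is removable exactly when
$$\tau>0,\qquad Y(\tau)v=0,\qquad v\ge0,\qquad v_i\ge1$$
is solvable. This is a singly non-linear system. Lemma 3 gives a solution of polynomial size, which can be checked in polynomial time.

It remains to test liveness in polynomial time. Maintain a subspace $W$, initially $V_I$, that contains every element of $V_I$ that is nonnegative at $t_0^+$. For each coordinate $i$ that is not identically zero on $W$, let $\phi_i(y)$ be the first Taylor coefficient of $y_i$ at $t_0$ that is not identically zero on $W$. All the nonnegative elements lie in the cone
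$$\Gamma=\{y\in W:\phi_i(y)\ge0\text{ for all these }i\}.$$

If some $\phi_i$ vanishes on $\Gamma$, replace $W$ by $W\cap\ker\phi_i$ and repeat. This lowers the dimension of $W$.

Otherwise $\Gamma$ contains a point $y^\circ$ at which every $\phi_i$ is positive. Then $I$ is live exactly when some $y\in\Gamma$ has $y(t_0)c_I>0$, because $y+\varepsilon y^\circ$ is a witness for small $\varepsilon>0$.

Every test is a linear program of polynomial size, since $W$ is always cut out of $V_I$ by setting Taylor coefficients to zero. ∎

## 6. Hardness

One reduction from 3-SAT gives all the lower bounds. Let $\Phi$ be a formula in $k$ variables. The loop has variables $h,q_1,\dots,q_k,z_1,\dots,z_k$. Define
$$r_i=\sum_{1\le j<i}3^jq_j,\qquad R_i=\sum_{1\le j<i}3^j<\frac{3^i}2,\qquad \rho=\sum_{j=1}^k3^jq_j.$$
Note the identity
$$\rho^2=\sum_i\big(9^iq_i^2+2\cdot3^iq_ir_i\big).\tag{4}$$

Write $\rho'$ for $\rho$ in the primed variables. The constraints are
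$$h\ge1,\qquad0\le q_i\le h,\qquad0\le z_i\le R_ih,\qquad z_i\ge r_i-R_i(h-q_i),$$
$$h'=h+\rho,\qquad\rho'-\rho\ge\sum_i\big(9^iq_i+2\cdot3^iz_i\big).$$
For each clause we also require that the sum of its literals is at least $h$, reading the literals as $q_i$ and $h-q_i$. This is a closed loop of polynomial size. The only nonzero entry of $c$ is the $1$ in $h\ge1$.

**Suppose $\Phi$ is satisfiable.** Let $u$ be the state in which $h=1$, $q$ is a satisfying assignment, and $z_i=q_ir_i$. By (4), the sequence $x(n)=(1+\rho(u))^nu$ is an integer run. So the loop terminates over neither field, is not bounded, and has no MΦRF.

**Suppose $\Phi$ is unsatisfiable.** We claim that for every real $\alpha$,
$$P(\alpha)u\ge0\quad\Longrightarrow\quad u=0.\tag{5}$$

The hypothesis says that $(u,\alpha u)$ satisfies the constraints with $h\ge0$ in place of $h\ge1$. If $h=0$, then $u=0$. Otherwise scale so that $h=1$. Then $\alpha=1+\rho$, so
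$$\rho^2\ge\sum_i\big(9^iq_i+2\cdot3^iz_i\big).$$
Moreover, $z_i\ge q_iz_i\ge q_ir_i-R_iq_i(1-q_i)$. Substituting this and using (4) gives
$$0\ge\sum_i3^i(3^i-2R_i)\,q_i(1-q_i).$$
So every $q_i$ is $0$ or $1$. The clause constraints then say that $q$ satisfies $\Phi$, a contradiction. This proves (5).

Fix $\beta\in\{0,1\}$ and $\tau\ge0$, and let $M(t)=P(\beta+t)$. By (5), $M(\tau)$ has full column rank $d$. By (5) and (S), there is a strictly positive row vector $\eta$ with $\eta M(\tau)=0$.

Choose $d$ rows $R$ such that $\Delta=\det M_R$ is nonzero at $\tau$, and put
$$y(t)=\frac{\Delta(t)\,\eta-\eta M(t)\operatorname{adj}M_R(t)}{\Delta(\tau)},$$
where the second term is placed in the coordinates $R$. Then $yM=0$, $\deg y\le d$ and $y(\tau)=\eta$.

Taking all $\tau>0$ shows that no row is removable from the set of all rows. Taking $\tau=t_0$ shows that this set is live, since $\eta c>0$. By Lemmas 11 and 9, the loop is bounded and has an MΦRF. In particular, it terminates over $\mathbb R$ and over $\mathbb Q$.

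Each property in Theorems 1 and 2 therefore holds for this loop exactly when $\Phi$ is unsatisfiable. This completes the proofs of both theorems. ∎
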